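\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\hh}{\hat{\mathfrak h}}
\newcommand{\bh}{\hat{\mathfrak b}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbf S}
\newcommand{\bX}{\mathbf X}
\newcommand{\bv}{\mathbf v}
\newcommand{\rr}{\mathsf r}
\newcommand{\cc}{\mathsf c}
\newcommand{\mm}{\mathsf m}
\newcommand{\mc}{\mathcal}
\newcommand{\const}{\mathrm{const}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

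\begin{document}

\title[Affine Gaudin models and Stokes multipliers]
{Non-local integrals of motion of affine Gaudin models and Stokes multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the eigenvalues of the transfer matrices of the trigonometric Gaudin model of affine $\mathfrak{sl}_N$ are Stokes multipliers of affine opers whose additional singularities have trivial monodromy. The result covers any number of sites, arbitrary highest weight modules and all excited states. Conversely, every solution of the Bethe ansatz equations occurs in the spectrum. This establishes, for these models, the correspondence conjectured by Feigin and Frenkel and made explicit for $N=2$ by Gaiotto, Lee, Vicedo and Wu, and by Kotousov and Lukyanov.

The case of one site of level one gives the formula for the non-local integrals of motion of the quantum KdV model predicted by Feigin, Jimbo and Mukhin.
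\end{abstract}
\maketitle

\section{Introduction}

The spectrum of the Gaudin model of a simple Lie algebra is described by opers with trivial monodromy. Feigin and Frenkel \cite{FF} conjectured that the same is true for affine Lie algebras, where the model is a two-dimensional quantum field theory. They proposed this as the general principle behind the ODE/IM correspondence of \cite{DT}, \cite{BLZ2}, \cite{BLZ3}. Affine Gaudin models have local integrals of motion, see \cite{LVY}, and non-local ones. The latter are the Taylor coefficients of transfer matrices, and their eigenvalues should be the Stokes data of an affine oper.

For affine $\mathfrak{sl}_2$ there are several precise forms of this prediction. Feigin, Jimbo and Mukhin \cite{FJM} were led by quantum toroidal algebras to conjecture that the non-local integrals of motion of the quantum KdV (qKdV) model \cite{BLZ1} have eigenvalues given by polynomials in affine Gaudin Bethe roots. Gaiotto, Lee, Vicedo and Wu \cite{GLVW} interpreted the transfer matrices as Kondo line defects and conjectured that their eigenvalues are Stokes multipliers. Kotousov and Lukyanov \cite{KL} constructed the transfer matrices of an anisotropic model with any number of sites and proposed the corresponding differential equations.

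Transfer matrices and Stokes data are known to obey the same functional relations in many cases, see \cite{MRV}, \cite{FH}, \cite{MMR}. These relations have many solutions, and they do not tell which oper belongs to a given eigenvector. For qKdV, the highest weight vector was treated in \cite{BLZ2}, the solutions with real roots at large momentum were classified in \cite{CM}, and the free fermion point was studied in \cite{MR}. For general weights or several sites, the evidence known to us consists of checks at low orders and low levels, see \cite{GLVW}, \cite{KL}, \cite{LM}.

\medskip

In this paper we prove the correspondence for the trigonometric Gaudin model of affine $\mathfrak{sl}_N$. The model has transfer matrices $\bT_1(\la),\dots,\bT_{N-1}(\la)$ acting on a tensor product of arbitrary highest weight modules. We show that they commute, and that each joint eigenvector $\bv$ determines a unique collection $u$ of Bethe roots such that
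\[
\bT_k(\la)\,\bv=T_k(\cc_k\la;U_u)\,\bv,\qquad k=1,\dots,N-1 .
\]
Here $T_k(\la;U_u)$ are the Stokes multipliers of the Miura oper $U_u$ with these roots, and $\cc_k$ are explicit constants. The oper has trivial monodromy away from the origin and the sites, and every solution of the Bethe ansatz equations arises in this way, see Theorem \ref{main}. In particular, all eigenvalues are entire functions of $\la$. The eigenvalue formula conjectured in \cite{FJM} follows, see Corollary \ref{kdv}.

\medskip

The proof uses no functional relations. First, we place the Verma module of highest weight zero at a moving point and lift an eigenvector to the larger tensor product. The poles of the lift are Bethe roots. This reduces all eigenvalues to a single sequence of polynomials, the eigenvalues on highest weight vectors, see Proposition \ref{link}. Second, we apply this to extremal vectors of integrable modules. Together with the spectral flow, it gives a difference equation for these polynomials in the twisting parameter, see Proposition \ref{diff}. The Stokes multipliers satisfy the same equation. Third, we show that its entire solutions with the appropriate growth are unique up to normalization, see Theorem \ref{vacuum}.

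Several ingredients are borrowed. The transfer matrices are built as in \cite{BLZ1}, \cite{BHK}, \cite{KL}, with currents dressed as in \cite{FJM}. The idea of treating a Bethe root as an additional site comes from \cite{FFR}. The difference equation is based on the reproduction procedure of \cite{MV}, whose effect on connection coefficients was studied for $N=2$ in \cite{MMR}. Analyticity in the twisting parameter was used in \cite{BLZ2}.

We do not treat other Lie types or the isotropic Kondo limit. We also do not count the solutions of the Bethe ansatz equations, and we allow the roots attached to an eigenvector to collide.

\medskip

Section \ref{sec:notation} introduces the Gaudin Hamiltonians and the opers. In Section \ref{sec:IM} we define the transfer matrices and state the main theorem. Section \ref{sec:BA} contains the algebraic part of the proof, and Section \ref{sec:Stokes} the study of the Stokes multipliers. The two sides are compared in Section \ref{sec:compare}, and Section \ref{sec:KdV} deals with the qKdV model. Estimates of the integrals are collected in the Appendix.

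\section{Notation}\label{sec:notation}

\subsection{Affine $\mathfrak{sl}_N$}
Fix $N\ge2$ and write $\ii=\sqrt{-1}$. The algebra $\gh$ is spanned by $X_m$ ($X\in\mathfrak{sl}_N$, $m\in\Z$), a central element $K$ and a derivation $d$, with
\[
[X_m,Y_n]=[X,Y]_{m+n}+m\delta_{m+n,0}\operatorname{tr}(XY)K,\qquad [d,X_m]=mX_m .
\]
We identify the Cartan subalgebra $\hh$ with its dual by the invariant form, so that the null root $\delta$ is $K$, see \cite{Kac}. Let $\al_i,\omega_i$ ($i\in\Z/N\Z$) be the simple roots and the fundamental weights, and let $\rho=\sum_i\omega_i$. We call the elements of $\Z/N\Z$ colors. A bar denotes the projection to the Cartan subalgebra $\{x\in\C^N\mid\sum_j x_j=0\}$ of $\mathfrak{sl}_N$. In terms of matrix units with indices modulo $N$, put $f_i=E_{i+1,i}$, $h_i=E_{i,i}-E_{i+1,i+1}$, and
\[
f_i(t)=\sum_{m\in\Z}f_{i,m}t^{-m},\qquad h_i^>(t)=\sum_{m>0}h_{i,m}t^{-m}.
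\]

The model depends on a twist $\mu\in\hh$, which we write as
\[
\mu\equiv\kappa\,(d+x)\bmod\C\delta,\qquad \theta=1/\kappa .
\]
With the convention $x_{j+N}=x_j-1$ we have $(\mu,\al_j)=\kappa(x_j-x_{j+1})$. We call $\mu$ \emph{admissible} if $\kappa$ is positive and irrational, and $(\mu,\al)\notin\Z_{<0}$ for all positive real roots $\al$. The word generic means outside a countable union of hypersurfaces. For $J\subset\{1,\dots,N\}$ put $x_J=\sum_{j\in J}x_j$, and let
\[
\mm_k(x)=\max_{|J|=k}|e^{2\pi\ii x_J}| .
\]

\subsection{Gaudin Hamiltonians}
Let $M=M_1\otimes\dots\otimes M_\ell$ be a tensor product of $\gh$ modules in category $\mc O$, placed at distinct points $z_1,\dots,z_\ell\in\C^\times$, called sites. A superscript $(a)$ denotes the action on $M_a$. Let $\Omega$ be the invariant tensor of $\gh$ and $\Omega^0$ its part in $\hh\otimes\hh$. Let $\Omega^>$ be the sum of its parts in $\gh_\al\otimes\gh_{-\al}$ over all roots $\al$ with $\bar\al>0$ and all roots $\al=m\delta$ with $m<0$. The trigonometric Gaudin Hamiltonians are
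\begin{equation}\label{H}
H_a(\mu)=\mu^{(a)}-\frac12\Omega^0_{aa}+\sum_{b\ne a}r_{ab},\qquad
r_{ab}=\Omega^>_{ab}+\frac{z_b}{z_a-z_b}\Omega_{ab}.
\end{equation}
The roots in $\Omega^>$ are the positive ones for a total order on the root lattice, so $r_{ab}+\frac12\Omega^0_{ab}$ solves the classical Yang--Baxter equation. On vectors of weight $\La$ we have $H_a=\sum_{b\ne a}(r_{ab}+\frac12\Omega^0_{ab})+(\mu-\frac12\La)^{(a)}$. Hence the $H_a$ commute.

Let $\mc C$ be the Casimir operator, equal to $(\La,\La+2\rho)$ on a module of highest weight $\La$. We use the generating function
\[
\bS(z)=\frac12(\mu,\mu)+\sum_a\Bigl(\zeta_aH_a+\frac12\zeta_a(1+\zeta_a)\,\mc C^{(a)}\Bigr),\qquad \zeta_a=\frac{z_a}{z-z_a}.
\]
Its terms with denominator $z_a-z_b$ add up to $\zeta_a\zeta_b\Omega_{ab}$. So $\bS(z)$ is regular at $z_a=z_b$, where it becomes the generating function in which $M_a\otimes M_b$ is a single site.

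\subsection{Opers and Stokes multipliers}\label{sec:opers}
Let $\kappa>0$ be irrational. Consider a series $U(z)=\mu+\sum_{n\ge1}p_nz^{-n}$ with $p_n\in\hh$, convergent for large $z$. Put
\[
p_{i,n}=(p_n,\al_i),\qquad K_n=\sum_ip_{i,n},\qquad S(U)=\frac12(U,U)-(\rho,z\partial_zU).
\]
The affine Miura oper of $U$ is the system
\begin{equation}\label{oper}
\partial_z\psi_j=-P_j\psi_{j+1},\qquad
P_j=\kappa\,z^{(\mu,\al_j)-1}\exp\Bigl(-\sum_{n\ge1}\frac{p_{j,n}}{n}\frac{\la^n}{z^n}\Bigr),\qquad j\in\Z/N\Z .
\end{equation}
Rescaling $z$ and the $\psi_j$ removes $\la$ from the exponentials and multiplies $P_0$ by $\la^\kappa$. If $U$ is rational, we say that the monodromy at a point of $\C^\times$ is trivial when, in this rescaled form, all solutions are single-valued near the point for all $\la$. For $N=2$ these systems are the $\la$-opers of \cite{GLVW}, \cite{MMR}.

Define $Z=z^\kappa(1+\cdots)$ by $Z\,(dZ/Z)^N=\prod_jP_j\cdot dz^N$, where the dots stand for a power series in $\la/z$. Define $\varrho_j=Z^{x_j}(1+\cdots)$, $1\le j\le N$, by $\prod_j\varrho_j=1$ and $\varrho_j/\varrho_{j+1}=P_jZ\,dz/dZ$ for $j<N$. Then \eqref{oper} is equivalent to the following equation for $\Psi=\psi_1/\varrho_1$:
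\begin{equation}\label{scalar}
\begin{gathered}
(-Z\partial_Z-v_N)\cdots(-Z\partial_Z-v_1)\Psi=Z\Psi,\\
v_j=Z\partial_Z\log\varrho_j=x_j+\sum_{n\ge1}v_{j,n}\la^nZ^{-n\theta}.
\end{gathered}
\end{equation}
We have $\sum_jv_{j,n}=0$. For fixed $K_m$, the passage from $(x,p_{j,n})$ to $(x,v_{j,n})$ is affine, triangular and invertible. If all $K_m$ vanish, it reads
\begin{equation}\label{vp}
v_{j,n}-v_{j+1,n}=\theta\,p_{j,n}\qquad(j\in\Z/N\Z).
\end{equation}

Let $W(Z)=Z^{(1-N)/2N}\exp(-NZ^{1/N})$. By the standard theory of subdominant solutions, see \cite{DDT}, \cite{MRV}, for each $m\in\Z$ there is a unique solution $\Psi_m\sim W(e^{2\pi\ii m}Z)$ as $Z\to\infty$ with $\arg Z=-2\pi m$. The asymptotics is locally uniform in $\la$, the solution is holomorphic in $\la$, and any $N$ consecutive $\Psi_m$ form a basis. The \emph{Stokes multipliers} are the entire functions $T_k(\la;U)=\sum_{n\ge0}T_{k,n}(U)\la^n$ defined by
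\begin{equation}\label{stokes}
\sum_{k=0}^N(-1)^k\,T_k(\la;U)\,\Psi_k=0,\qquad T_0=1 .
\end{equation}

\section{Integrals of motion}\label{sec:IM}

\subsection{Transfer matrices}
Introduce the following currents on $M$:
\[
F_i(t)=\sum_aF_i^{(a)}(t),\qquad F_i^{(a)}(t)=z_a^{\delta_{i,0}}f_i^{(a)}(t),\qquad
Y_i(t)=\exp\Bigl(-\theta\sum_{m>0}\frac{h_{i,m}}mt^{-m}\Bigr),
\]
where $h_{i,m}$ acts diagonally. Matrix elements of products of the $F_i$ are rational functions, independent of the order of the factors. On $(\C^\times)^m$ their only poles are at collisions of two variables of adjacent colors, and these have order at most two.

Consider configurations of $Nn$ distinct points $t_l=e^{\ii\varphi_l}$ on the unit circle, with colors $i_l$. We require that there are $n\geq1$ points of each color, and that the points of colors $j-1$ and $j$ alternate for every $j$. Points of the same color are unordered. The arcs going counterclockwise from a point of color $j-1$ to the next point of color $j$ are said to be occupied by $j$. Let $\xi_j$ be their total length, and let $\sigma(\varphi)\subset\{1,\dots,N\}$ be the set of all $j$ occupying $e^{\ii\varphi}$. At a point of color $j$, the element $j$ of $\sigma$ is replaced by $j+1$. Thus $k=|\sigma|$ is constant, $0<k<N$, and $\sum_j\xi_j=2\pi k$. We denote the space of such configurations by $\mc X_{k,n}$. For $0<\varphi_l<2\pi$ we have
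\begin{equation}\label{xi}
e^{\ii(x,\xi)}=e^{2\pi\ii x_{\sigma(0)}}\prod_le^{\ii\varphi_l(x,\bar\al_{i_l})}.
\end{equation}

Put $C(t)=\prod_{l<l'}|t_l-t_{l'}|^{-(\al_{i_l},\al_{i_{l'}})}$. The \emph{non-local integrals of motion} are
\begin{equation}\label{G}
\bG_{k,n}=\int_{\mc X_{k,n}}C(t)^\theta\,e^{\ii(x,\xi)}\prod_lF_{i_l}(t_l)\prod_lY_{i_l}(t_l)\prod_ld\varphi_l ,
\end{equation}
and the \emph{transfer matrices} are
\[
\bT_k(\la)=\sum_{|J|=k}e^{2\pi\ii x_J}+\sum_{n\ge1}\bG_{k,n}\la^n .
\]
By Lemma \ref{coulomb}, the matrix elements of \eqref{G} converge for large $\Re\theta$. By resolution of singularities they continue meromorphically in $\theta$, with poles at rational points, see \cite{At}. They are entire in $x$. Rotating all $t_l$ simultaneously shows that $\bG_{k,n}$ commutes with $d$, so it preserves weights.

For $N=2$, after a rescaling of the diagonal Heisenberg algebra, $F_i(t)Y_i(t)$ are the vertex operators of \cite{KL}, with anisotropy parameter $\beta^2=1-K/\kappa$.

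\subsection{Commutation with the Gaudin Hamiltonians}

\begin{prop}\label{commute}
We have $[H_a,\bG_{k,n}]=0$.
\end{prop}
\begin{proof}
Fix $i$, drop it from the notation, and let $D=t\partial_t$ and $h=h_{i,0}$. We claim that
\begin{equation}\label{cobracket}
[r_{ab},F^{(a)}+F^{(b)}]=(h+h^>+KD)^{(a)}F^{(b)}-F^{(a)}h^{>(b)}.
\end{equation}
Let $i\ne0$. Then $\Omega$ commutes with $f\otimes1+1\otimes f$. The real roots in $\Omega^>$ contribute $\sum_{m\in\Z}h_{i,m}t^{-m}\otimes f+K\otimes Df$, and the imaginary roots contribute $-f\otimes h^>-\sum_{m<0}h_{i,m}t^{-m}\otimes f$. For $i=0$ the left side equals $z_a[\Omega^>,f\otimes1]-z_b[\Omega^0+\Omega^>_{21},1\otimes f]$. Since $f_0$ is the highest root vector, the real roots do not contribute, and we get \eqref{cobracket} again.

Similarly, for $m>0$,
\begin{align*}
[\mu^{(a)}-\tfrac12\Omega^0_{aa},F^{(a)}]&=\bigl(h^{(a)}+K^{(a)}D-\kappa D-\kappa(x,\bar\al_i)+1\bigr)F^{(a)},\\
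[r_{ab},h_{i,m}^{(a)}+h_{i,m}^{(b)}]&=-mK^{(a)}h_{i,m}^{(b)}.
\end{align*}
Put $\tilde H_a=H_a+K^{(a)}d$, where $d$ acts diagonally. Then $[\tilde H_a,h_{i,m}]=\kappa m\,h^{(a)}_{i,m}$, and so $[\tilde H_a,Y]=-h^{>(a)}Y$. Also $\kappa DY=h^>Y$. Adding up, we obtain
\[
\tilde H_a(\mu-\bar\al_i)\,FY-FY\,\tilde H_a(\mu)=-\kappa\bigl(D+(x,\bar\al_i)-\theta\bigr)\bigl(F^{(a)}Y\bigr).
\]
Apply this to the product of all $F_{i_l}(t_l)Y_{i_l}(t_l)$. The total shift of $\mu$ is zero. Move the $Y$'s to the right using $Y_i(t)F_j(t')=(1-t'/t)^{-\theta(\al_i,\al_j)}F_j(t')Y_i(t)$. The result is
\[
\Phi\cdot\Bigl[\tilde H_a,\prod_lF_{i_l}\prod_lY_{i_l}\Bigr]
=-\kappa\sum_lt_l\partial_{t_l}\Bigl(\Phi\,F^{(a)}_{i_l}\prod_{l'\ne l}F_{i_{l'}}\prod_{l'}Y_{i_{l'}}\Bigr),
\]
where $\Phi=\prod_lt_l^{(x,\bar\al_{i_l})-\theta}\prod_{l<l'}(t_l-t_{l'})^{-\theta(\al_{i_l},\al_{i_{l'}})}$. After division by $\Phi$ this is an identity of rational matrix elements. Since $\sum_{l'\ne l}(\al_{i_l},\al_{i_{l'}})=-2$, formula \eqref{xi} shows that $\Phi$ is locally a constant multiple of $C^\theta e^{\ii(x,\xi)}$ on $\mc X_{k,n}$.

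When the other points are fixed, $t_l$ runs over an arc whose ends are points of adjacent colors. For large $\theta$ the boundary terms vanish there. Hence $[\tilde H_a,\bG_{k,n}]=0$, and $K^{(a)}d$ commutes with $\bG_{k,n}$.
\end{proof}

\subsection{The spectrum}
Let each $M_a$ be a highest weight module, with highest weight $\La_a$. For a sum $\beta$ of simple roots, let $M[\beta]$ be the subspace of weight $\sum_a\La_a-\beta$. A \emph{collection of roots} of type $\beta$ is an unordered family $u$ of complex numbers $u_j$ with colors $i_j$, such that $\sum_j\al_{i_j}=\beta$. Put
\begin{equation}\label{Uu}
U_u(z)=\mu+\sum_a\frac{z_a\,\La_a}{z-z_a}-\sum_j\frac{u_j\,\al_{i_j}}{z-u_j}.
\end{equation}
We call $u$ \emph{regular} if the points $0,z_a,u_j$ are all distinct. For regular $u$, the function $S(U_u)$ has no poles at the $u_j$ if and only if
\begin{equation}\label{BAE}
\frac{(\La_0,\al_{i_j})}{u_j}+\sum_{a=1}^\ell\frac{(\La_a,\al_{i_j})}{u_j-z_a}-\sum_{l\ne j}\frac{(\al_{i_l},\al_{i_j})}{u_j-u_l}=0\qquad\text{for all }j,
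\end{equation}
where $\La_0=\mu-\rho-\sum_{a\ge1}\La_a+\beta$. These are the affine Gaudin Bethe ansatz equations, with a site of highest weight $\La_0$ at the origin. Finally, set
\[
\cc_k=(-1)^{k+1}\,\ii^{-N}\,e^{-\pi\ii\theta(k+N/2)}\,\Gamma(\theta)^N .
\]

\begin{thm}\label{main}
Let $\mu$ be admissible, and let $M_1,\dots,M_\ell$ be any highest weight modules.
\begin{enumerate}
\item[(i)] The operators $\bG_{k,n}$ and $H_a$ all commute.
\item[(ii)] For each joint eigenvector $\bv\in M[\beta]$ there is a unique collection of roots $u$ of type $\beta$ such that
\begin{equation}\label{spectrum}
\bT_k(\la)\,\bv=T_k(\cc_k\la;U_u)\,\bv\quad(0<k<N),\qquad \bS(z)\,\bv=S(U_u)\,\bv .
\end{equation}
If $u$ is regular, it solves \eqref{BAE}.
\item[(iii)] The oper of $U_u$ in \textup{(ii)} has trivial monodromy at all points of $\C^\times\setminus\{z_1,\dots,z_\ell\}$. If the $M_a$ are integrable, it also has trivial monodromy at the sites.
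\item[(iv)] Every regular solution $u$ of \eqref{BAE} corresponds by \eqref{spectrum} to a non-zero vector $\bv\in M[\beta]$.
\end{enumerate}
\end{thm}

The proof is completed in Section \ref{sec:proof}.

\section{Bethe Ansatz}\label{sec:BA}

\subsection{Eigenvalues on highest weight vectors}\label{sec:hw}
In this section $\bX$ denotes a non-commutative polynomial, with constant coefficients, in the $\bG_{k,n}$ and the coefficients of $\bS(z)$ at $z=\infty$. It acts on every tensor product $M$ and has the following properties.
\begin{enumerate}
\item[(a)] It preserves weights and is polynomial in the $z_a$. It commutes with the maps induced by homomorphisms of the factors. A trivial factor can be omitted, and two factors at the same point can be merged.
\item[(b)] It commutes with $H_a$ whenever $z_a$ differs from the other sites.
\item[(c)] A product of singular vectors of weights $\La_a$ is an eigenvector. The eigenvalue is $X(U)$, where $U=\mu+\sum_a\zeta_a\La_a$ and $X(U)$ is a polynomial in the $p_n=\sum_az_a^n\La_a$ which does not depend on $M$.
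\end{enumerate}
For $\bS(z)$ the eigenvalue in (c) is $S(U)$, by a direct computation. For $\bG_{k,n}$, note that a product of singular vectors generates a highest weight module over $\gh[z]$ with weights $p_n$. The eigenvalue $G_{k,n}(U)$ is obtained by replacing the currents in \eqref{G} by the highest matrix element $\langle\prod_lF_{i_l}(t_l)\rangle_U$. It is a polynomial in the $p_{i,m}$, $m\ge1$, homogeneous of degree $n$ if $\deg p_{i,m}=m$.

\medskip
\noindent{\it Example.} Let $n=1$, and let $t_j$ be the point of color $j$. The matrix element is linear in $p_1$, so it suffices to compute it on the level one module of highest weight $\omega_j$. In the free fermion realization it is minus the product of the propagators $\sqrt{t_lt_{l-1}}/(t_l-t_{l-1})$, $1\le l\le N$, with an extra factor $t_{l-1}/t_l$ for $l\le j$. Hence
\begin{equation}\label{one}
\Bigl\langle\prod_lF_l(t_l)\Bigr\rangle_U=-\prod_{l=1}^N\frac{t_l}{t_l-t_{l-1}}\cdot\sum_{j=0}^{N-1}p_{j,1}\frac{t_0}{t_j}.
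\end{equation}

\subsection{Bethe roots as additional sites}\label{sec:link}
Let $M$ be a tensor product of highest weight modules. Here we allow the sites to coincide. Merge the factors at equal points into modules $M_A$ at distinct points $z_A$, and let $M^{\rm sing}$ be the tensor product of the spaces of singular vectors of the $M_A$.

Let $V=\C\bv_0\oplus V'$ be the Verma module of highest weight zero, where $V'$ is the maximal proper submodule. It is generated by $N$ singular vectors, of weights $-\al_i$. Place $V$ at a variable point $u$, and let $H(u)$ be the Hamiltonian \eqref{H} of this site on $M\otimes V$.

\begin{lem}\label{lift}
Fix the modules and $\beta$. For generic $\mu$ and all $z_a\in\C^\times$ the following holds. Each $\bv\in M[\beta]$ has a unique lift $\bv(u)\in\bv\otimes\bv_0+M\otimes V'$ of the same weight, rational in $u$, with $H(u)\bv(u)=0$. It is regular at $u=0,\infty$, and it is constant only if $\bv\in M^{\rm sing}$. Moreover, $\bX\,\bv(u)=(\bX\bv)(u)$.
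\end{lem}
\begin{proof}
Mark the new site by $\bullet$. We have $H(u)=H(\infty)+\sum_Az_A\Omega_{\bullet A}/(u-z_A)$, and the image of $H(u)$ lies in $M\otimes V'$. Both $H(0)$ and $H(\infty)$ differ from $\mu^{(\bullet)}$ by operators independent of $\mu$ and of the sites. So for generic $\mu$ they are invertible on the finite-dimensional weight space of $M\otimes V'$ in question. This gives existence, uniqueness and regularity. The last formula follows from uniqueness, (a) and (b).

The constant lifts are the solutions $\tilde\bv$ of the linear system
\[
H(\infty)\tilde\bv=0,\qquad \Omega_{\bullet A}\tilde\bv=0\quad\text{for all }A.
\]
All vectors of $M^{\rm sing}\otimes\bv_0$ solve it. Send $\mu$ to infinity in a generic direction. The first equation, rescaled, becomes $\tilde\bv\in M\otimes\bv_0$. The other equations then say that $\tilde\bv\in M^{\rm sing}\otimes\bv_0$. By semicontinuity of the rank, there are no other solutions for generic $\mu$. Only finitely many systems occur, one for each pattern of coincidences among the sites.
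\end{proof}

\begin{prop}\label{link}
Let $\mu$ be generic, and let $\bv\in M[\beta]$ be a joint eigenvector of some set of operators $\bX$. Then there is a collection $u$ of non-zero roots of type $\beta$ such that the eigenvalue of each of these $\bX$ is $X(U_u)$.
\end{prop}
\begin{proof}
We use induction on the height of $\beta$. Suppose that $\bv\in M^{\rm sing}$, and take a non-zero component of $\bv$ which has a definite weight $\sum_{a\in A}\La_a-\beta_A$ in each $M_A$. By (c), it suffices to place roots of total type $\beta_A$ at $z_A$.

Otherwise $\bv(u)$ has a pole at some $u_1\in\C^\times$. By (a) and Lemma \ref{lift}, its leading Laurent coefficient is a joint eigenvector in $M\otimes V'$, with $V'$ placed at $u_1$, and has the same eigenvalues. The module $V'$ has a finite filtration whose quotients are highest weight modules $V_i$ of highest weights $-\al_i$. So the same eigenvalues occur in $(M\otimes V_i)[\beta-\al_i]$ for some $i$. Apply the induction hypothesis. In \eqref{Uu}, a site of weight $-\al_i$ at $u_1$ is the same as a root of color $i$.
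\end{proof}

\begin{cor}\label{commute2}
The operators $\bG_{k,n}$ commute on every tensor product of highest weight modules.
\end{cor}
\begin{proof}
Let $\bX$ be a commutator of two of them. We show that $\bX$ vanishes on all $M[\beta]$ by induction on the height of $\beta$. The case $\beta=0$ follows from (c). Let $\beta\ne0$. By continuity and (a), we may assume that $\mu$ is generic, the sites are distinct, and the $M_a$ are irreducible Verma modules.

The module $V'$ is a quotient of the sum of the Verma modules of highest weights $-\al_i$. By induction, $\bX$ therefore kills the part of $\bv(u)$ in $M\otimes V'$. Thus $(\bX\bv)(u)=\bX(\bv\otimes\bv_0)$ is polynomial in $u$. It is regular at infinity, hence constant. So $\bX\bv\in M^{\rm sing}\cap M[\beta]=0$.
\end{proof}

\subsection{A difference equation}\label{sec:diff}
Let $\mu$ be generic. There is a unique series $f=(\mu,\al_i)+O(z^{-1})$ such that
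\begin{equation}\label{riccati}
z\partial_zf+f^2=(U,\al_i)f .
\end{equation}
Put $\rr_iU=U-f\al_i$. This is the reproduction procedure of \cite{MV}. Equation \eqref{riccati} says exactly that $S(U-f\al_i)=S(U)$. The map $\rr_i$ is an involution, it preserves the $K_n$, and it replaces $\mu$ by its reflection $s_i\mu$.

Let $\nu$ be an integral weight of $\mathfrak{sl}_N$. Write the translation by $\nu$ in the extended affine Weyl group as $t_\nu=s_{i_1}\cdots s_{i_l}\pi$, where $\pi$ is a rotation of the Dynkin diagram. Put $\rr_\nu=\rr_{i_1}\cdots\rr_{i_l}\pi$. This map replaces $x$ by $x+\nu$.

\begin{prop}\label{diff}
We have $G_{k,n}(\rr_\nu U)=e^{2\pi\ii(\nu,\bar\omega_k)}G_{k,n}(U)$.
\end{prop}
\begin{proof}
Let $\bh$ be the standard Borel subalgebra and $w$ an element of the affine Weyl group. Our operators are also defined on highest weight modules for $w\bh$. Sections \ref{sec:hw} and \ref{sec:link} apply to these modules, with $\al_i,\rho$ replaced by $w\al_i,w\rho$. Take the twist $w\mu$ and a product of $w\bh$-singular vectors of weights $w\La_a$, and let $U=\mu+\sum_a\zeta_a\La_a$. The eigenvalue of $\bS(z)$ is $S(U)$. Denote the eigenvalue of $\bG_{k,n}$ by $G^w(U)$. We claim that
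\begin{equation}\label{step}
G^{ws_i}(U)=G^w(\rr_iU).
\end{equation}

Let the $M_a$ be irreducible modules whose highest weights $\La_a$ are fundamental. They are integrable, so they are highest weight modules for every $w\bh$. For the twist $ws_i\mu$, the vector of weight $ws_i\sum_a\La_a$ has eigenvalues $G^{ws_i}(U)$ and $S(U)$. Its weight differs from $w\sum_a\La_a$ by a multiple of $w\al_i$. By Proposition \ref{link} for $w\bh$, the same eigenvalues equal $G^w(\tilde U)$ and $S(\tilde U)$, where
\[
\tilde U=s_i\mu+\sum_a\zeta_a\La_a-\al_i\sum_j\frac{u_j}{z-u_j}.
\]
Thus $\tilde U=U-f\al_i$ with $f(\infty)=(\mu,\al_i)$, and $S(\tilde U)=S(U)$. Hence $\tilde U=\rr_iU$. If each fundamental weight occurs at least $n$ times, the resulting values of the $p_{j,m}$, $m\le n$, are Zariski dense. This proves \eqref{step}.

Now take $w=s_{i_1}\cdots s_{i_l}$, so that $t_\nu\bh=w\bh$. By \eqref{step}, for the twist $t_\nu\mu$ the eigenvalue on a product of $t_\nu\bh$-singular vectors of weights $t_\nu\La_a$ is $G^w(\pi U)=G_{k,n}(\rr_\nu U)$. Pull the modules back by the spectral flow automorphism, which sends a root vector $X_m$ of finite weight $\bar\al$ to $X_{m-(\nu,\bar\al)}$. The vectors become $\bh$-singular, of weights $\La_a$. The current $F_i(t)$ is multiplied by $t^{(\nu,\bar\al_i)}$, and $Y_i(t)$ is unchanged. By \eqref{xi}, the operator $\bG_{k,n}$ at $x+\nu$ is $e^{2\pi\ii(\nu,\bar\omega_k)}$ times the operator $\bG_{k,n}$ at $x$ on the pulled back modules.
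\end{proof}

\section{Stokes multipliers}\label{sec:Stokes}

\subsection{A product formula}
The Mellin transform turns \eqref{scalar} into a first order difference equation. We compute the $T_k$ from its connection matrix in the sense of Birkhoff.

Let $E$ be the shift operator $g(s)\mapsto g(s-\theta)$. Put $\hat v_j=x_j+\sum_nv_{j,n}\la^nE^n$ and $\gamma(s)=\prod_j\Gamma(s-x_j)$. Define formal series in $\la$ by
\begin{align*}
A(s)&=(s-\hat v_N)\cdots(s-\hat v_1)=\sum_{n\ge0}A_n(s)\la^nE^n,\\
B(s)&=\gamma(s+1)^{-1}A(s)\gamma(s)=1+\sum_{n\ge1}B_n(s)\la^nE^n ,
\end{align*}
so that $B_n(s)=A_n(s)\gamma(s-n\theta)/\gamma(s+1)$. For $n\ge1$ we have $\deg A_n\le N-2$, and each term of $A_n$ omits at least one of the linear factors. Stirling's formula and the reflection formula give
\begin{equation}\label{Bn}
|B_n(s)|\le\const\cdot\sum_j(1+|s-x_j|)^{-1}\prod_l(1+|s-x_l|)^{-n\theta},
\end{equation}
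as long as the $s-x_j-n\theta$ stay away from the integers and the $v_{j,m}$ are bounded. Hence the products
\[
\Pi_+=\cdots B(s+1)B(s),\qquad \Pi_-=B(s-1)B(s-2)\cdots,\qquad \Pi_+\Pi_-=\sum_{n\ge0}\Pi_n(s)\la^nE^n
\]
converge in each order in $\la$. Put $\mc T_0(s)=\prod_j(1-e^{2\pi\ii(x_j-s)})$.

\begin{prop}\label{product}
We have
\begin{equation}\label{prod}
\sum_{k=0}^N(-1)^k\,T_{k,n}\,e^{-2\pi\ii ks}=\Pi_n(s)\,\mc T_0(s-n\theta).
\end{equation}
In particular $T_{k,0}=\sum_{|J|=k}e^{2\pi\ii x_J}$, and $T_{k,n}$ is a polynomial in the $v_{j,m}$, homogeneous of degree $n$. Its coefficients are entire in $x$ and holomorphic for $\Re\theta>0$.
\end{prop}
\begin{proof}
We work order by order in $\la$. The function $\gamma\mc T_0$ is entire in $(s,x)$. By the maximum principle, so is
\[
\gamma\,\Pi_-\mc T_0=\lim_{m\to\infty}A(s-1)\cdots A(s-m)\,\gamma(s-m)\,\mc T_0 .
\]
Therefore $\mc T=\Pi_+\Pi_-\mc T_0$ is holomorphic for large $\Re s$. It has period $1$, so it is entire. For $n\ge1$, $\Pi_n(s)\to0$ as $\Im s\to\pm\infty$. Hence $\mc T=\sum_{k=0}^N(-1)^k\tilde T_ke^{-2\pi\ii ks}$ with $\tilde T_0=\tilde T_N=1$.

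Consider
\[
\tilde\Psi_m=\int\gamma(s)\,\bigl(\Pi_+^{-1}e^{-2\pi\ii ms}\bigr)\,Z^{-s}\,ds
\]
over a loop which starts and ends at $-\infty$ and encloses all poles. The coefficient $g(s)$ of $Z^{-s}$ satisfies $g(s+1)=A(s)g(s)$, so $\tilde\Psi_m$ solves \eqref{scalar}. For $\arg Z=-2\pi m$, deform the loop to the line $\Re s=|Z|^{1/N}$. On this line the coefficients of $\Pi_+^{-1}-1$ tend to zero uniformly as $|Z|\to\infty$. By Stirling's formula, $\int\gamma(s)|Z|^{-s}ds$ is asymptotic to a non-zero multiple $cW(|Z|)$, and the integral of the absolute value is $O(W(|Z|))$.

Thus all coefficients of $\tilde\Psi_m-c\Psi_m$ are $o(W(|Z|))$ on this ray. The first non-zero coefficient would solve \eqref{scalar} with $\la=0$, which has no such solution. So $\tilde\Psi_m=c\Psi_m$. Finally, $\sum_k(-1)^k\tilde T_k\tilde\Psi_k$ is the loop integral of the entire function $\gamma\,(\Pi_-\mc T_0)Z^{-s}$, and it vanishes. Hence $\tilde T_k=T_k$.
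\end{proof}

\subsection{Symmetries and estimates}

\begin{lem}\label{sym}
We have $T_{k,n}(\rr_iU)=T_{k,n}(U)$ and $T_{k,n}(\rr_\nu U)=e^{2\pi\ii(\nu,\bar\omega_k)}T_{k,n}(U)$.
\end{lem}
\begin{proof}
Let $g$ be the termwise primitive of $P_i$. For $\la=1$, the function $f=z\partial_z\log g$ solves \eqref{riccati}. The substitution
\begin{equation}\label{gauge}
\psi_i\mapsto\psi_i/g,\qquad \psi_{i+1}\mapsto g\psi_{i+1}+\psi_i
\end{equation}
replaces $P_j$ by $P_jg^{-(\al_i,\al_j)}$. Up to a constant rescaling of the $\psi_j$, this replaces $U$ by $\rr_iU$. It preserves $Z$ and, up to a constant, $\psi_i/\varrho_i$. For the solution $\Psi_m$ we have $\psi_j/\varrho_j\sim(e^{2\pi\ii m}Z)^{(j-1)/N}W(e^{2\pi\ii m}Z)$. So the solutions $\Psi_m$ of the two systems correspond to each other up to a common factor, and \eqref{stokes} is unchanged.

For the same reason, a cyclic relabeling of the $\psi_j$ multiplies $\Psi_m$ by the $m$-th power of a fixed root of unity. Hence $T_k(\la;\rr_\nu U)/T_k(\la;U)$ is a constant, which is found from $T_{k,0}$.
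\end{proof}

By a \emph{tube} we mean a set of $x$ on which $\Re x$ is bounded. By a \emph{ray} we mean $x=\ii R\eta$, $R\to+\infty$, where $\eta$ is real and has distinct coordinates. On a ray, $\mm_k(x)=e^{2\pi\ii x_J}$, where $J$ labels the $k$ smallest coordinates of $\eta$.

\begin{lem}\label{growth}
Fix the $v_{j,m}$. On each tube, $T_{k,n}/\mm_k$ is bounded. If $v_{j,m}=0$ for $m\ge2$, then on each ray
\[
T_{k,n}/\mm_k=\frac1{n!}\,(T_{k,1}/\mm_k)^n+o(R^{-Nn\theta}).
\]
\end{lem}
\begin{proof}
Choose $\Im s$ between the $k$-th and the $(k+1)$-st smallest of the numbers $\Im x_j$. Then $|e^{2\pi\ii ks}\mc T_0(s-n\theta)|\le2^N\mm_k$. Locally in $\Re x$, choose $N+1$ values of $\Re s$ with spacing $1/(N+1)$ such that no $\Re(s-x_j)-m\theta$, $0\le m\le n$, is close to an integer. At these points $\Pi_n(s)$ is bounded, by \eqref{Bn}. The discrete Fourier transform of \eqref{prod} gives the first statement.

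On a ray, take $s$ imaginary and halfway between those two numbers. Then $|s+m-x_j|$ is comparable to $R+|m|$ for $m\in\Z$. Each term of $A_l$ now omits $l$ linear factors. Therefore, also after bounded shifts of $s$,
\[
B_l(s+m)=O\bigl((R+|m|)^{-l-Nl\theta}\bigr),\qquad \partial_sB_1(s+m)=O\bigl((R+|m|)^{-2-N\theta}\bigr).
\]
So, up to $o(R^{-Nn\theta})$, the coefficient $\Pi_n$ equals $\sum_{m_1>\dots>m_n}\prod_iB_1(s+m_i)$, and this equals $\Pi_1^n/n!$. On both sides of \eqref{prod}, all terms except the one with $e^{-2\pi\ii ks}$ are exponentially smaller than $|e^{-2\pi\ii ks}|\mm_k$. Hence $T_{k,n}/\mm_k=e^{2\pi\ii kn\theta}\Pi_n(s)$ up to an exponentially small error. The second statement follows.
\end{proof}

\subsection{The Jacobian}
By homogeneity, $T_{k,n}$ is a linear function of $p_n$ plus a polynomial in $p_1,\dots,p_{n-1}$. Let $D_n(x)$ be the Jacobian of $(T_{k,n})_{0<k<N}$ with respect to $(p_{i,n})_{0<i<N}$ at fixed $K_n$. Put
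\[
\Gamma_n(x)=\prod_{j=1}^N\prod_{l=j+1}^{j+N-1}\Gamma(n\theta+x_j-x_l).
\]

\begin{prop}\label{jacobian}
The product $D_n\Gamma_n$ is non-zero and independent of $x$. In particular, for admissible $\mu$ the functions $K_m$ and $T_{k,m}$ $(1\le m\le n)$ freely generate the algebra of polynomials in the $p_{i,m}$ $(1\le m\le n)$.
\end{prop}
\begin{proof}
Let $X=x_i-x_{i+1}$. By \eqref{riccati}, the linear part of $\rr_i$ is $p_n\mapsto p_n-X(X-n\theta)^{-1}p_{i,n}\al_i$. Its determinant is $(n\theta+X)/(n\theta-X)=\Gamma_n(s_ix)/\Gamma_n(x)$. By Lemma \ref{sym}, $D_n\Gamma_n$ is invariant under the affine Weyl group. It is holomorphic when $\Re x$ is near the closed fundamental alcove, so it is entire. Since
\begin{equation}\label{mprod}
\prod_{k=1}^{N-1}\mm_k(x)=\exp\Bigl(\pi\sum_{1\le j<l\le N}|\Im(x_j-x_l)|\Bigr),
\end{equation}
Lemma \ref{growth} and Stirling's formula show that it has polynomial growth. Being periodic, it is constant.

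It remains to show that $D_n(x)\ne0$ for generic $x$. Let $v_{j,m}=0$ for $m\ne n$, and suppose that all $T_{k,n}$ vanish. By \eqref{prod}, $\sum_{m\in\Z}B_n(s+m)=0$. Multiplying by $\gamma(s)/\gamma(s-n\theta)$, we get
\[
\sum_{m\ge0}A_n(s+m)\prod_j\frac{(s-x_j-n\theta)_m}{(s-x_j)_{m+1}}
=-\sum_{m\ge1}A_n(s-m)\prod_j\frac{(s-x_j-m+1)_{m-1}}{(s-x_j-n\theta-m)_m},
\]
where $(s)_m=s(s+1)\cdots(s+m-1)$. The poles of the left side lie in $x_j+\Z_{\le0}$, and those of the right side in $x_j+n\theta+\Z_{>0}$. So both sides are entire. Since $\deg A_n\le N-2$, the left side is $O(1/s)$ in the right half-plane, and the right side is $O(1/s)$ in the left half-plane. Hence both vanish. Thus $\sum_{m\ge0}B_n(s+m)=0$, and so $B_n=0$. On the other hand,
\begin{equation}\label{An}
A_n(s)=-\sum_jv_{j,n}\prod_{l>j}(s-x_l)\prod_{l<j}(s-n\theta-x_l).
\end{equation}
Evaluating at $s=x_N,x_{N-1},\dots$ in turn, we find that all $v_{j,n}$ vanish.

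Finally, admissibility implies that all $\Gamma_n(x)$ are finite.
\end{proof}

\section{Comparison of the two sides}\label{sec:compare}

\subsection{The first coefficient}

\begin{lem}\label{first}
If $K_1=0$, then $G_{k,1}=\cc_kT_{k,1}$.
\end{lem}
\begin{proof}
We may take $\theta$ large. Put
\[
I_{k,j}=\int\prod_{l=1}^N\Bigl(2\sin\frac{\xi_l}2\Bigr)^{\theta-1}e^{\ii(x,\xi)-\ii(\xi_1+\dots+\xi_j)}\,d\xi_1\cdots d\xi_{N-1},
\]
where $0<\xi_l<2\pi$ and $\sum_l\xi_l=2\pi k$. Since $t_l/t_{l-1}=e^{\ii\xi_l}$, formula \eqref{one} gives, for any $K_1$,
\begin{equation}\label{G1}
G_{k,1}=2\pi(-1)^{k+1}\ii^{-N}\sum_{j=0}^{N-1}p_{j,1}I_{k,j}.
\end{equation}

Let $a_j(s)=\prod_{l>j}(s-x_l)\prod_{l\le j}(s-\theta-x_l)$. By \eqref{An}, $A_1=\theta^{-1}\sum_{j=1}^Nv_{j,1}(a_j-a_{j-1})$. We use the integral
\begin{equation}\label{beta}
\chi_\theta(y)=\int_0^{2\pi}\Bigl(2\sin\frac\xi2\Bigr)^{\theta-1}e^{\ii y\xi}d\xi
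=\frac{2\pi e^{\pi\ii y}\,\Gamma(\theta)}{\Gamma(\frac{1+\theta}2+y)\Gamma(\frac{1+\theta}2-y)}.
\end{equation}
With $y_l=x_l-s+\frac{1+\theta}2$, the reflection formula gives
\[
a_j(s)\frac{\gamma(s-\theta)}{\gamma(s+1)}\,\mc T_0(s-\theta)=\frac{e^{\pi\ii N\theta/2}}{\Gamma(\theta)^N}\prod_{l\le j}\chi_\theta(y_l-1)\prod_{l>j}\chi_\theta(y_l).
\]
By Poisson summation, the sum of the product of the $\chi_\theta$ over all integer shifts of $s$ is $2\pi\sum_k(-1)^ke^{\pi\ii k\theta}I_{k,j}\,e^{-2\pi\ii ks}$. Using $I_{k,N}=I_{k,0}$, \eqref{vp} and \eqref{prod}, we obtain
\[
T_{k,1}=2\pi\,e^{\pi\ii\theta(k+N/2)}\,\Gamma(\theta)^{-N}\sum_{j=0}^{N-1}p_{j,1}I_{k,j}.\qedhere
\]
\end{proof}

\subsection{All coefficients}

\begin{thm}\label{vacuum}
We have $G_{k,n}(U)=\cc_k^n\,T_{k,n}(U)$ for all $0<k<N$ and $n\ge1$.
\end{thm}
\begin{proof}
Fix $k$ and $n$. Both sides are meromorphic for $\Re\theta>0$, so we may assume that $\theta$ is irrational and large compared with $n$ and $N$. By Proposition \ref{jacobian} there is a unique expansion
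\[
G_{k,n}=\sum_Qc_Q(x)\,Q,
\]
where $Q$ runs over the monomials of degree $n$ in the $K_m$ and $T_{l,m}$, $m\ge1$, and the $c_Q$ are meromorphic. Let $T_{l_1,m_1},\dots,T_{l_e,m_e}$ be the Stokes factors of $Q$. By Proposition \ref{diff} and Lemma \ref{sym},
\begin{equation}\label{periodic}
c_Q(x+\nu)=e^{2\pi\ii(\nu,\,\bar\omega_k-\bar\omega_{l_1}-\dots-\bar\omega_{l_e})}c_Q(x)
\end{equation}
for all integral weights $\nu$.

Fix a tube, independent of $\theta$, over a neighborhood of a fundamental domain of the root lattice. Since $\theta$ is large, no $\Gamma_m$ has a pole in it. So $c_Q$ is holomorphic in the tube, and it is entire by \eqref{periodic}. In the tube, the coefficients of $G_{k,n}/\mm_k$ and of $T_{l,m}/\mm_l$, as polynomials in the $p_{i,m}$, have at most polynomial growth in $x$, by Lemmas \ref{laplace} and \ref{growth}. By Proposition \ref{jacobian} and \eqref{mprod}, so do the inverse Jacobians $D_m^{-1}\prod_l\mm_l$. Inverting the triangular change of variables from the $p_{i,m}$ to the $K_m$ and $T_{l,m}/\mm_l$, we get
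\[
|c_Q(x)|\,\mm_{l_1}(x)\cdots\mm_{l_e}(x)\le\const\cdot(1+|x|)^{\const}\,\mm_k(x).
\]
The same bound holds for each Fourier mode $e^{2\pi\ii(\chi,x)}$ which occurs in $c_Q$. Let $\Im x$ go to infinity in both directions along the projection of the $j$-th coordinate vector. This gives
\[
\chi_j+\sum_{i=1}^e\Bigl(1-\frac{l_i}N\Bigr)\le1-\frac kN,\qquad -\chi_j+\sum_{i=1}^e\frac{l_i}N\le\frac kN .
\]
Adding these inequalities, we find $e\le1$. If $e=1$, both are equalities, so $\chi_j=(l_1-k)/N$ for all $j$. Hence $\chi=0$ and $l_1=k$. If $e=0$, then $\chi_j\in-k/N+\Z$ by \eqref{periodic}, so $(\chi,x)=x_J$ for a set $J$ with $k$ elements. Therefore
\[
G_{k,n}=\sum_{|J|=k}a_J\,e^{2\pi\ii x_J}+\sum_{m=1}^nb_m\,T_{k,m},
\]
where $a_J$ and $b_m$ are polynomials in $K_1,\dots,K_n$ which do not depend on $x$, and $b_n$ is a constant.

Fix the $K_m$ and the $v_{j,m}$, and let $x$ run along a ray. The $p_{i,m}$ are affine in $x$, so Lemma \ref{laplace} gives
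\begin{equation}\label{decay}
G_{k,n}/\mm_k=O\bigl(R^{-Nn\theta+2Nn^2+n}\bigr).
\end{equation}
If all $v_{j,m}$ vanish, so do all $T_{k,m}$ with $m\ge1$. Then \eqref{decay}, applied on all rays, shows that $a_J=0$.

Next, let $v^*$ be the value of the $v_{j,m}$ which corresponds by \eqref{vp} to $U^*=\mu+(\omega_0-\omega_1)z^{-1}$. Take a ray with $\eta_1<\dots<\eta_N$, and let $L\ne0$ be the constant of Lemma \ref{laplace}. By Lemmas \ref{first} and \ref{growth}, at $v=v^*$ we have
\[
R^{Nm\theta}\,T_{k,m}/\mm_k\longrightarrow\frac{(L/\cc_k)^m}{m!}\qquad(1\le m\le n).
\]
This holds for any $K_1,\dots,K_n$, since $T_{k,m}$ depends only on $x$ and $v$. As $N\theta>2Nn^2+n$, comparison with \eqref{decay} gives $b_1=\dots=b_{n-1}=0$. Finally, at $U=U^*$ Lemma \ref{laplace} gives $L^n=b_n(L/\cc_k)^n$. So $b_n=\cc_k^n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:proof}
Part (i) is Proposition \ref{commute} together with Corollary \ref{commute2}.

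\medskip
(ii) For generic $\mu$, existence follows from Proposition \ref{link} and Theorem \ref{vacuum}. Let $\mu$ be any admissible twist. The coefficient of $z^{-n}$ in $S(U)$ is $(\mu+n\rho,p_n)$ plus lower terms, and $(\mu+n\rho,\delta)=\kappa+nN\ne0$. By Proposition \ref{jacobian}, each $p_n$ is therefore a polynomial in the $K_m$, the $G_{k,m}$ and the coefficients of $S(U)$. Substituting the numbers $\sum_a(\La_a,\delta)z_a^m$ and the corresponding operators, we obtain commuting $\hh$-valued operators $\mathbf p_n$ on $M[\beta]$. Condition \eqref{spectrum} is equivalent to
\[
\mathbf p_n\bv=\Bigl(\sum_az_a^n\La_a-\sum_ju_j^n\al_{i_j}\Bigr)\bv\qquad(n\ge1).
\]
This proves uniqueness. Each $\mathbf p_n$ is continuous near $\mu$, and a joint eigenvalue of finitely many commuting matrices is a limit of joint eigenvalues at nearby parameters. The roots converge when their power sums do. So existence at $\mu$ follows from the generic case.

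On Verma modules the $\mathbf p_n$ are polynomial in the highest weights. Thus the roots also depend continuously on the highest weights.

\medskip
(iii) First let the $M_a$ be integrable and $\mu$ generic. For each $w$, Proposition \ref{link} for $w\bh$ expresses the eigenvalues of $\bv$ as $G^w(U^w)$ and $S(U^w)$. Here $U^w$ has the form \eqref{Uu}, with twist $w^{-1}\mu$ and its own collection of roots. By \eqref{step} and the uniqueness just proved, $U^{ws_i}=\rr_iU^w$. Hence the function $g$ in \eqref{gauge} is a power of $z$ times $\tilde y/y$, where $y$ and $\tilde y$ are polynomials whose zeros are the roots of color $i$ of $U^w$ and of $U^{ws_i}$. The roots of other colors do not change.

Fix $z^0\in\C^\times$. All $P_j$ are meromorphic at $z^0$. If $P_i$ has a pole there, so does $g$. Then the meromorphic substitution \eqref{gauge} decreases the number of roots located at $z^0$. After finitely many steps all $P_j$ are holomorphic at $z^0$, so the monodromy is trivial. The monodromy along a fixed small circle is continuous in $\mu$, so the statement extends to all admissible $\mu$.

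Now fix $\mu$, $\beta$ and the sites, and let the $M_a$ be Verma modules. At a root different from $0$ and the sites, the system \eqref{oper} becomes Fuchsian, with integer exponents, after the $\psi_j$ are multiplied by integer powers of the local coordinate. For each pattern of coincidences, triviality of the monodromy is thus an algebraic condition. So the set of $(\La_a)$ for which (iii) holds is constructible. It contains all sufficiently dominant integral weights, since for these $M[\beta]$ does not change when we pass to the irreducible quotients. Hence it is dense, and (iii) holds for all weights by continuity. Every joint eigenvalue on a quotient also occurs on the Verma modules.

\medskip
(iv) Let $u^0$ be a regular solution. For each root $u_j^0$ add a new site $z_j'$, in general position, carrying the Verma module of highest weight $\epsilon_j\rho$. Take Verma modules at the old sites as well, and keep $\mu$ and $\beta$. The Bethe ansatz equations of this model, multiplied by $u_j$, are affine in $\epsilon$, with the invertible Cauchy matrix $\bigl(z_l'/(u_j-z_l')\bigr)$. They are therefore equivalent to $\epsilon=\epsilon(u)$, where $\epsilon(u)$ is a regular function on the irreducible variety $\mc U$ of labeled regular collections. We have $\epsilon(u^0)=0$. Let $\mc U'\subset\mc U$ be the set of those $u$ which occur in the spectrum for $\epsilon=\epsilon(u)$. It is Zariski closed.

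For $\epsilon=0$, take the highest weight vectors at the old sites and the singular vectors of weights $-\al_{i_j}$ at the new ones. Their product is an eigenvector with roots $u_j=z_j'$. So for every small $\epsilon$ there is an eigenvector with roots $u_j$ close to $z_j'$. If $u_j=z_j'$, then the double pole of $\bS(z)$ at $z_j'$ shows that $\epsilon_j\rho$ and $\epsilon_j\rho-\al_{i_j}$ have the same Casimir eigenvalue, which means $\epsilon_j=0$. Hence, when all $\epsilon_j$ are non-zero, this collection is regular, and $\epsilon=\epsilon(u)$ by (ii). It follows that $\dim\mc U'=\dim\mc U$, and so $\mc U'=\mc U$.

In particular, $u^0$ occurs for $\epsilon=0$. It then occurs in a tensor product of irreducible subquotients of the Verma modules. If one of them had a lower highest weight than its Verma module, then (ii) for this tensor product, together with uniqueness, would force $u^0$ to have a root at that site. This is not the case. So $u^0$ occurs in the tensor product of the irreducible quotients, in which the new factors are trivial. This is a quotient of $M$, so $u^0$ occurs in $M$. \qed

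\section{The qKdV model}\label{sec:KdV}

Let $N=2$, and let $M$ be the basic module, of highest weight $\omega_0$, placed at a point $v$. In this section we follow the notation of \cite{FJM}:
\[
r=\kappa,\qquad \hat\pi=(\mu,\al_1),\qquad \beta=1-\theta,\qquad 2P=-\hat\pi/r .
\]
Here $P$ is the momentum in the normalization of \cite{BLZ1}, and $\beta$ is called $\beta^2$ there. We assume that $\mu$ is admissible and $r>1$.

The space $\bigoplus_{L\ge0}M[L\delta]$ is the Fock space of the $h_{1,m}$. By the vertex operator realization of the basic module, on this space the product of the currents in \eqref{G} is
\[
(-v)^n\,C(t)^{-1}\exp\Bigl(-\sum_l\sum_{m>0}\frac{h_{i_l,-m}}mt_l^m\Bigr)\exp\Bigl(\beta\sum_l\sum_{m>0}\frac{h_{i_l,m}}mt_l^{-m}\Bigr).
\]
Also $e^{\ii(x,\xi)}=e^{2\ii P(\pi-\xi_1)}$. Taking $h_{1,-m}$ and $\beta h_{1,m}$ as the oscillators, we see that $\bG_{1,n}=(-v)^n\boldsymbol G_n$, where $\boldsymbol G_n$ is the non-local integral of motion of \cite{BLZ1}.

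Denote the roots of colors $0$ and $1$ by $s_j$ and $t_j$, and put ${\rm p}_m=\sum_j(s_j^m-t_j^m)$. Then $p_{0,m}=v^m-2{\rm p}_m$ and $p_{1,m}=2{\rm p}_m$. We have $\La_0\equiv(r-\hat\pi-2)\omega_0+(\hat\pi-1)\omega_1$ modulo $\C\delta$, so \eqref{BAE} is the system of \cite[Lemma 7.3]{FJM}.

\begin{cor}\label{kdv}
There are polynomials $r_n$ in the ${\rm p}_m$, of degree at most $n$ and independent of $L$, with the following properties. Each joint eigenvalue of the $\boldsymbol G_n$ at level $L$ has the form $r_n(s,t)$, $n\geq 1$, for a unique collection $s_1,\dots,s_L,t_1,\dots,t_L$. Its oper has trivial monodromy at all points of $\C^\times$, and the collection solves \eqref{BAE} if it is regular. Every regular solution of \eqref{BAE} occurs. The polynomials are $r_n=(-\cc_1/v)^nT_{1,n}$, and
\[
r_1=\frac{4\pi^2\,\Gamma(1-2\beta)}{\Gamma(1-\beta-2P)\,\Gamma(1-\beta+2P)}
\Bigl(1-\frac1v\,\frac{2(1-2\beta)}{1-\beta+2P}\sum_{j=1}^L(s_j-t_j)\Bigr).
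\]
\end{cor}
\begin{proof}
The Hamiltonian $H_1$ is a scalar on $M[L\delta]$. So everything except the last formula follows from Theorem \ref{main} and Proposition \ref{jacobian}. By \eqref{G1} and \eqref{beta}, the latter with $2\theta-1$ in place of $\theta$,
\[
G_{1,1}=-\frac{4\pi^2\,\Gamma(2\theta-1)}{\Gamma(\theta-2P)\,\Gamma(\theta+2P)}\Bigl(p_{0,1}-\frac{\theta-1-2P}{\theta+2P}\,p_{1,1}\Bigr).
\]
It remains to substitute the values of $p_{0,1}$ and $p_{1,1}$.
\end{proof}

This proves the description of the eigenvalues in \cite[Conjecture 7.4]{FJM}, including the formula for $r_1$, provided that for colliding roots the Bethe ansatz equations are read as the condition of trivial monodromy. It also identifies all the polynomials $r_n$, which are given by \eqref{prod}.

\appendix
\section{Estimates of the integrals}

Fix $k$, $n$ and a set $J\subset\{1,\dots,N\}$ with $k$ elements. For a configuration in $\mc X_{k,n}$, let $\tau$ be the total length of the arcs on which $\sigma\ne J$.

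\begin{lem}\label{coulomb}
Let $\Delta$ be a product of $q$ factors $|t_l-t_{l'}|^{-1}$, in each of which the two colors are adjacent or equal. If $\theta\ge q$, then $C^\theta\Delta\le\const\cdot\tau^{Nn\theta-q}$ on $\mc X_{k,n}$.
\end{lem}
\begin{proof}
For $0<\epsilon\le2\pi$, join two neighboring points if the arc between them has length at most $\epsilon$. This divides the points into clusters. Up to a bounded error, $-\log|t_l-t_{l'}|$ is the integral of $d\epsilon/\epsilon$ over those $\epsilon$ for which $t_l$ and $t_{l'}$ lie in one cluster.

Suppose that a cluster has $n_j$ points of color $j$. Since the colors alternate, $|n_j-n_{j-1}|\le1$. The sum of $-(\al_{i_l},\al_{i_{l'}})$ over the pairs in the cluster is
\[
\sum_jn_j-\frac12\sum_j(n_j-n_{j-1})^2=\sum_j\min(n_{j-1},n_j).
\]
This is non-negative, and it is positive if the cluster contains two points of adjacent or equal colors. Let $m(\epsilon)$ be the total over all clusters, and let $q(\epsilon)\le q$ be the number of factors of $\Delta$ which lie inside clusters. Then
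\[
\log(C^\theta\Delta)=-\int_0^{2\pi}\bigl(\theta m(\epsilon)-q(\epsilon)\bigr)\frac{d\epsilon}\epsilon+O(1),
\]
and the integrand is non-negative. For $\epsilon\ge\tau$ we have $\sigma=J$ on all arcs between clusters. Then each cluster has the same number of points of every color, and $m(\epsilon)=Nn$.
\end{proof}

\begin{lem}\label{laplace}
Let $\theta>2Nn^2$. The coefficients of $G_{k,n}/\mm_k$, as a polynomial in the $p_{i,m}$, are bounded functions of $x$. On each ray they are $O(R^{-Nn\theta+2Nn^2})$. For $U^*=\mu+(\omega_0-\omega_1)z^{-1}$, on a ray with $\eta_1<\dots<\eta_N$ we have
\[
R^{Nn\theta}\,G_{k,n}(U^*)/\mm_k\longrightarrow L^n/n!,
\]
where $L\ne0$ does not depend on $n$.
\end{lem}
\begin{proof}
We have $(x,\xi)=\int_0^{2\pi}x_{\sigma(\varphi)}d\varphi$, so $|e^{\ii(x,\xi)}|\le\mm_k$. On a ray, $|e^{\ii(x,\xi)}|\le\mm_ke^{-cR\tau}$ for some $c>0$, where $J$ labels the $k$ smallest coordinates of $\eta$. The first two statements now follow from Lemma \ref{coulomb} with $q\le2Nn^2$.

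The currents $F_i$ are additive in tensor products. Hence the connected parts, or cumulants, of $\langle\prod_lF_{i_l}(t_l)\rangle_U$ are linear in the $p_m$. By homogeneity, the connected part with $m$ points of each color is linear in $p_m$. So for $U=U^*$ the matrix element is a sum over the partitions of the points into $n$ blocks, each with one point of every color. By \eqref{one}, a block $t_1,\dots,t_N$, labeled by colors, contributes the factor
\begin{equation}\label{chain}
-\prod_{l=2}^N\frac{t_l}{t_l-t_{l-1}} .
\end{equation}

Configurations with $\tau$ bounded away from zero give an exponentially small contribution. For the others, call the maximal closed arcs on which $\sigma\ne J$ excursions. Each excursion has the same number of points of every color, so their number $e$ is at most $n$. As coordinates take the $e$ initial points of the excursions and the $Nn-e$ gaps inside them, whose sum is $\tau$. By Lemma \ref{coulomb}, the integrand divided by $\mm_k$ is at most $\const\cdot\tau^{Nn\theta-(N-1)n}e^{-cR\tau}$. So the configurations with $e$ excursions contribute $O(R^{-Nn\theta-(n-e)})$, and only $e=n$ matters.

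For $e=n$, rescale the gaps by $R$ and use dominated convergence. The factors of $C$ which join different excursions have product tending to $1$. A block not contained in one excursion has a bounded factor in \eqref{chain}, and its contribution vanishes in the limit. So the limiting integrand is a product over the $n$ unordered excursions, and the limit is $L^n/n!$, where $L$ is the limit for $n=1$. For $n=1$, expression \eqref{chain} equals $-\prod_{l\ge2}e^{\ii\xi_l/2}/(2\ii\sin\frac{\xi_l}2)$, whose argument tends to a constant as $\tau\to0$. Thus $L$ is a non-zero multiple of the integral of a positive function.
\end{proof}

\end{document}
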